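\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ub}{\overline U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Sym}{\operatorname{Sym}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
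\newtheorem{lemma}[theorem]{Lemma}

\title{Boundary Fluctuations of Brownian Motion Conditioned to Avoid Poissonian Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We analyze the shape of the Wiener sausage of a Brownian particle conditioned to avoid Poissonian obstacles of a fixed radius up to a large time $t$. To first order this set is a ball of radius $R\asymp t^{1/(d+2)}$, and the confinement theorems control its boundary with an error $R^{1-\kappa}$ for a small $\kappa>0$. We show that for $d\ge3$ the displacement of the boundary in a given direction is tight, and that the sausage differs from a ball by a volume of order at most $R^{d-1}$. For $d=2$ the boundary is rough. Its displacement, divided by $\sqrt{\log t}$, converges to a Gaussian variable of variance $1/(8\pi)$, and displacements in different directions are logarithmically correlated. The area between the sausage and the disc is asymptotic to $R\sqrt{\log t}$. None of these limits depends on the obstacle radius. The proof uses a change of measure that deforms the Poisson cloud.
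\end{abstract}

\noindent\textbf{MSC2020 subject classifications.} Primary 60K37, 60F05; secondary 60J65, 82B24, 35R35.

\tableofcontents

\section{Introduction}

We study the region explored by a Brownian particle that survives for a long time among Poissonian obstacles. Fix $d\ge2$ and $a>0$. Let $\gamma$ be a standard Brownian motion in $\R^d$, with law $P_x$ when started from $x$. Place a closed ball of radius $a$ at each point of an independent Poisson process of unit intensity. The particle survives until time $t$ exactly when its Wiener sausage $W_t$ contains no Poisson point. The law of the surviving path is therefore
\[
 \mu_t(\dd\gamma)=\alpha_t^{-1}e^{-|W_t|}P_0(\dd\gamma),
 \qquad W_t=\bigcup_{s\le t}\overline B(\gamma_s,a),
\]
where $\alpha_t$ is the survival probability. This is also the zero-variance law for estimating $\alpha_t$. Blanchet, Dupuis and Liu \cite{BDL} recently built an asymptotically optimal importance sampler for $\alpha_t$ from the first-order description of $\mu_t$, in which the sausage is a ball. Our goal is to describe the fluctuations around that ball.

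The first-order picture is classical. Donsker and Varadhan \cite{DV} found the exponential rate of $\alpha_t$. It is the cost of clearing a ball of radius
\[
 R=\Big(\frac{\lambda t}{d\,v_d}\Big)^{1/(d+2)}
\]
and keeping the path inside. Here $v_d$ is the volume of the unit ball and $\lambda$ is its principal Dirichlet eigenvalue for $-\Delta$. Sznitman \cite{Sz91} for $d=2$ and Povel \cite{Povel} for $d\ge3$ proved that the path stays in a ball of radius $R+O(R^{1-\kappa})$ for some $\kappa>0$. Fukushima \cite{Fuk} showed that the sausage fills almost all of this ball. For random walk among Bernoulli obstacles, the shape theorem is due to Bolthausen \cite{Bol} in the plane, and to Berestycki and Cerf \cite{BC} and Ding, Fukushima, Sun and Xu \cite{DFSX} in higher dimensions. The last paper also bounds the number of boundary sites by $R^{d-1}(\log R)^C$, and it raises the problem of finding the true scale of the boundary fluctuations.

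Our main contribution addresses this problem in the Brownian model. Let $c_t$ be the barycenter of $W_t$. For a unit vector $\theta$, define the radius $\cR_t(\theta)$ of the sausage in direction $\theta$ by
\begin{equation}\label{eq:radial}
 \frac{\cR_t(\theta)^d}{d}=\int_0^\infty\ind_{W_t}(c_t+r\theta)\,r^{d-1}\dd r .
\end{equation}
For a star-shaped set this is the usual radial function. The definition allows for the small holes of $W_t$. By Lemma~\ref{lem:defect}, $W_t$ typically differs from the star-shaped set with this radial function by a volume $O(R^{d-1})$. For $d\ge3$, Theorem~\ref{thm:high} states that under $\mu_t$
\[
 \cR_t(\theta)-R\quad\text{and}\quad
 \frac{|W_t\triangle B(c_t,R)|}{R^{d-1}}\quad\text{are tight}.
\]
For $d=2$, Theorems~\ref{thm:clt} and~\ref{thm:area} give
\[
 \frac{\cR_t(\theta)-R}{\sqrt{\log t}}\Longrightarrow N\Big(0,\frac1{8\pi}\Big),
 \qquad
 \frac{|W_t\triangle B(c_t,R)|}{R\sqrt{\log t}}\longrightarrow1\quad\text{in probability}.
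\]
The Gaussian limit holds jointly in several directions. Two directions at angle $R^{-\beta}$, $0\le\beta\le1$, have limiting correlation $\beta$. There is no restriction on $a$.

Heuristically, the second variation of the Donsker--Varadhan functional at the ball is a squared $H^{1/2}$ norm of the boundary displacement. At unit resolution, a Gaussian field with this energy has logarithmic variance on a circle and bounded variance on a sphere of higher dimension. The difficulty is that the true boundary is a disordered layer of obstacles. Its free energy is of order $R^{d-1}$ and is not explicit, while the events we study have cost of order one.

We therefore compare $\mu_t$ with itself. We move the Poisson points by a small deformation and bound the likelihood ratio from below with a test function. The deformation displaces the boundary near one point. Its strain on the boundary has bounded integral, however strongly it is localized, so the microscopic structure of the layer enters only through an error term.

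Several ingredients have precedents. Our coarse graining follows the spirit of the method of enlargement of obstacles \cite{Sz98}. Sznitman \cite{Sz23} used small dilations of the Poisson cloud to move eigenvalues, and slowly varying deformations of point processes are standard in Mermin--Wagner arguments \cite{Ri}. Gaussian limits are obtained from changes of variables in the theory of Coulomb gases \cite{Jo,AHM,LS}. The variations we compute are the domain variations of the one-phase free boundary problem \cite{AC}. We also use the quantitative Faber--Krahn inequality of Allen, Kriventsov and Neumayer \cite{AKN}, which strengthens that of Brasco, De Philippis and Velichkov \cite{BDV}.

Section~\ref{sec:model} fixes the scaling and records the classical inputs. Section~\ref{sec:energy} proves energy estimates of surface order, and Section~\ref{sec:deform} constructs the change of measure. The main theorems are proved in Section~\ref{sec:main}, and Section~\ref{sec:disc} lists what remains open. The appendix contains the proofs of three deterministic lemmas.

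\section{The conditioned law and its spectral representation}\label{sec:model}

\subsection{Scaling and notation}

Let $D$ be the open unit ball and $\Sp$ the unit sphere, with surface measure $\dd\theta$. Put
\[
 m=\frac{dv_d}{2\lambda},\qquad J=v_d+m\lambda,\qquad
 \eps=\frac1R,\qquad T=R^d,\qquad L=\log R .
\]
From now on we divide all lengths by $R$. The path then has duration $2mT$, the obstacles have radius $a\eps$, and their centers have intensity $T$. In these units we write $W$, $c_W$ and $\cR$ for the sausage, its barycenter and its radial function.

Let $\Ub$ be the smooth radial solution of $\Delta\Ub+\lambda\Ub=0$ on $\R^d$ with $\Ub'(1)=-1$, and put $U=\Ub\ind_D$. Then $\Ub(1)=0$ and $\Ub''(1)=d-1$, and Rellich's identity gives $\int U^2=m$. Fix $r_1\in(1,2)$ such that $\Ub'<0$ on $(0,r_1]$.

The constants $c,C$ depend only on $d$ and $a$ unless stated otherwise, and $\eps$ is always small. An event holds \emph{with high probability} if its probability tends to one as $t\to\infty$. The symbols $O_P$ and $o_P$ have their usual meaning.

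\subsection{The law of the obstacles}

For a bounded open set $V$, let $\Lambda(V)\le\Lambda_2(V)$ be the first two Dirichlet eigenvalues of $-\Delta$. Let $u_V\ge0$ be the projection of the constant function on the first eigenspace, normalized by $\int u_V^2=m$ and extended by zero. For a point configuration $\omega$, put $\cB=B(0,10)$ and
\[
 \Omega_\omega=\cB\setminus\bigcup_{x\in\omega}\overline B(x,a\eps),\qquad
 \Lambda=\Lambda(\Omega_\omega),\qquad u=u_{\Omega_\omega},\qquad
 E=E(\omega)=m\Lambda=\int|\nabla u|^2 .
\]

Let $\Pp$ be the joint law of the path $\gamma$, started uniformly in $\cB$, and the Poisson process $\omega$, conditioned on $\gamma\subset\Omega_\omega$. Given $\gamma$, the configuration $\omega$ is Poisson with intensity $T$ on $W^c$. The marginal law of $\omega$ has density $Z(\omega)/\mathcal Z$ with respect to the Poisson law, where
\[
 Z(\omega)=\int_\cB P_x(\gamma\subset\Omega_\omega)\dd x=:e^{-TE(\omega)}Y(\omega)
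\]
and $\mathcal Z$ is the normalizing constant. The eigenfunction expansion gives $Y\le|\cB|$ and
\begin{equation}\label{eq:Y}
 0\le Y(\omega)-\frac1m\Big(\int u\Big)^2\le|\cB|\,e^{-Tm(\Lambda_2(\Omega_\omega)-\Lambda)} .
\end{equation}
Call $\omega$ \emph{admissible} if $E(\omega)\le J+1$. Since $\|u\|_\infty\le C\Lambda^{d/4}$, admissible configurations satisfy $\|u\|_\infty\le C$ and $c\le Y\le C$. Clearing $B(0,1+a\eps)$ shows that
\begin{equation}\label{eq:Zlow}
 \mathcal Z\ge e^{-T(J+C\eps)} .
\end{equation}
In particular, $\omega$ is admissible with high probability.

\subsection{Classical inputs}

We use the following known results.
\begin{itemize}
\item[(I1)] Under $\mu_t$, with high probability the rescaled path is contained in a ball of radius $2$ \cite{Sz91,Povel}; see also \cite[Theorem 1]{Fuk}.
\item[(I2)] The Faber--Krahn and Krahn--Szeg\H o inequalities \cite{Hen} state that $\Lambda(V)\ge\lambda(v_d/|V|)^{2/d}$ and $\Lambda_2(V)\ge\lambda(2v_d/|V|)^{2/d}$. The first implies $m\Lambda(V)+|V|\ge J$.
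\item[(I3)] If $V$ is bounded and open with $|V|=v_d$, then \cite[Theorem 1.1]{AKN}
\[
 \Lambda(V)-\lambda\ge c\inf_x\big(|V\triangle B(x,1)|^2+\|u_V-U(\cdot-x)\|_2^2\big).
\]
\end{itemize}
Suppose that $m\Lambda(V)+|V|\le J+C\eps$. Then (I2) gives $|V|=v_d+O(\sqrt\eps)$. Rescaling and using (I2) and (I3), we find a point $x_0$ such that
\begin{equation}\label{eq:stab}
 \Lambda_2(V)-\Lambda(V)\ge c,\qquad
 |V\triangle B(x_0,1)|+\|u_V-U(\cdot-x_0)\|_2\le C\sqrt\eps .
\end{equation}

\section{Energy estimates of surface order}\label{sec:energy}

\subsection{Coarse graining}

Let $\omega$ be admissible and put $w=(u-\eps)_+$. Testing the eigenvalue equation with $\min(u,\eps)$ gives the first of the bounds
\begin{equation}\label{eq:low}
 \int_{\{u\le\eps\}}|\nabla u|^2\le C\eps,\qquad 0\le u^2-w^2\le C\eps .
\end{equation}
The distribution $\fm=\Delta u+\Lambda u$ is a nonnegative measure on $\R^d$ of mass $\Lambda\int u\le C$. As $u$ is a subsolution,
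\begin{equation}\label{eq:mean}
 \sup_{B(x,r)}u\le Cr^{-d}\int_{B(x,2r)}u,\qquad r\le C .
\end{equation}
If $x\in\omega$, the mean of $u$ over $\partial B(x,s)$ vanishes for $s\le a\eps$, and its derivative in $s$ is at most $Cs^{1-d}\fm(B(x,s))$. With \eqref{eq:mean} this gives
\begin{equation}\label{eq:flux}
 \sup_{B(x,r)}u\le C\eps^{2-d}\log(2+r/\eps)\,\fm(B(x,2r)),\qquad x\in\omega,\ r\le C .
\end{equation}
Let $\cN=\bigcup_{x\in\omega}B(x,4a\eps)$. By \eqref{eq:flux}, a grid cube of side $\eps$ that meets $\cN\cap\{w>0\}$ has $\fm$-mass at least $c\eps^{d-1}$ within distance $C\eps$. Hence
\begin{equation}\label{eq:layer}
 |\cN\cap\{w>0\}|\le C\eps .
\end{equation}

The next lemma associates with $\omega$ an empty set whose volume pays for its entropy.

\begin{lemma}[Coarse graining]\label{lem:cg}
There are a deterministic countable family of sets $S$ and numbers $\kappa(S)\ge0$ with $\sum_Se^{-\kappa(S)}\le1$ such that, for every admissible $\omega$, some member $S=S(\omega)$ satisfies
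\[
 S\cap\omega=\varnothing,\qquad |\{w>0\}\setminus S|\le C\eps,\qquad
 E+|S|\ge J+3\kappa(S)/T-C\eps .
\]
\end{lemma}

\begin{proof}
\textit{Step 1: active and light cubes.}
A cube of level $k$ is a cube of the grid of mesh $4^k\eps$. Here $0\le k\le k_1$, where $4^{k_1}\eps\in(1/4,1]$. A cube $Q$ is \emph{empty} if it contains no point of $\omega$. It is \emph{active} if it is not empty and $\sup_Qu>\eps$. Let $2Q$ and $Q^*$ be the concentric dilates of $Q$ by the factors $2$ and $20d$. By \eqref{eq:flux}, an active cube of level $k$ satisfies
\[
 \eps<\sup_{2Q}u\le C(k+1)\eps^{2-d}\fm(Q^*).
\]
There are thus at most $C(k+1)\eps^{1-d}$ such cubes. Call one of them \emph{light} if $\fm(Q^*)\le2^{k/2}\eps^{d-1}$. At most $C2^{-k/2}\eps^{1-d}$ of them are not light.

Let $k_0$ be a large constant, and let $Q$ be light of level $k\ge k_0$. Then $u\le Ck2^{k/2}\eps$ on $2Q$. Moreover, $2Q$ contains an empty cube of the grid of mesh $2^k\eps$. Otherwise we could apply \eqref{eq:flux} in each of these small cubes and use \eqref{eq:mean} to get the contradiction
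\[
 \sup_Qu\le\frac C{|Q|}\int_{2Q}u\le Ck2^{-kd}\eps^{2-d}\fm(Q^*)\le\eps .
\]

\textit{Step 2: the set and its entropy.}
Let $n_k$ be the number of light cubes of level $k$, and fix the level $k\ge k_0$ that maximizes $2^{kd}n_k$. For each light cube of this level choose one empty small cube as above. Let $\cF$ be their union, so that $|\cF|\ge2^{-d}\,2^{kd}n_k/T$.

Call a cube \emph{examined} if it is a cube of level $k_1$ meeting $\cB$ or a child of an active cube. Let $S$ be the union of $\cF$ and all empty examined cubes. A point of $\{w>0\}\setminus S$ lies in an active cube of level $0$, so this set has volume at most $C\eps$.

We describe $S$ by a prefix-free binary code. Starting from level $k_1$, record for each examined cube whether it is empty, light, active but not light, or none of these. Then record $k$ in unary, and use $Ck$ bits for each chosen small cube. Let $\kappa(S)$ be the shortest length of a code for $S$. Kraft's inequality gives $\sum_Se^{-\kappa(S)}\le1$. Since $n_i\le C2^{-id}T|\cF|$ for all $i\ge k_0$, Step 1 yields
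\begin{equation}\label{eq:code}
 \kappa(S)/T\le Ck_0^2\eps+Ck_02^{-k_0d}|\cF| ,
\end{equation}
with $C$ independent of $k_0$.

\textit{Step 3: the energy.}
Let $0\le\beta\le1$ equal one off $\cF$ and vanish on the concentric half-size copy of each chosen small cube, with $|\nabla\beta|\le C/(2^k\eps)$. Put $f=\beta w$. Testing the eigenvalue equation with $\beta^2w$ gives
\[
 \int|\nabla f|^2=\Lambda\int\beta^2uw+\int w^2|\nabla\beta|^2
 \le\Lambda\int f^2+C\eps+Ck^22^{-k}|\cF| .
\]
Also $\int f^2\ge m/2$, because $u=o(1)$ on $\cF$, and $|\{f>0\}|\le|S|-2^{-d}|\cF|+C\eps$. For large $k_0$, (I2) applied to $\{f>0\}$ gives $J\le E+|S|-2^{-d-1}|\cF|+C\eps$. Together with \eqref{eq:code}, this proves the lemma.
\end{proof}

\subsection{Comparison of the sausage with the eigenfunction}

\begin{proposition}[Energy of the sausage]\label{prop:energy}
With high probability under $\Pp$,
\begin{gather}
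 \big|E+|W|-J\big|+|W\triangle\{w>0\}|\le C\eps,\label{eq:en1}\\
 |W\triangle B(c_W,1)|+\|w-U(\cdot-c_W)\|_2\le C\sqrt\eps .\label{eq:en2}
\end{gather}
\end{proposition}

\begin{proof}
Split $\omega$ into $\omega_1$ and $\omega_2$ by independent fair coin tosses. Let $(\omega',p)$ be one of $(\omega,1)$, $(\omega_1,\frac12)$, $(\omega_2,\frac12)$, and mark the associated quantities with a prime. All three configurations are admissible with high probability.

The law of $(\gamma,\omega')$ has density $\mathcal Z^{-1}e^{-(1-p)T|W|}\ind\{\gamma\subset\Omega_{\omega'}\}$ with respect to the product of $\int_\cB P_x\dd x$ and the Poisson law of intensity $pT$. Summing over the values of $S'=S(\omega')$, we obtain
\[
 \E\big[e^{T((1-p)|W|+E'+p|S'|)-\kappa(S')};\ \omega'\text{ admissible}\big]\le|\cB|/\mathcal Z .
\]
Given $\gamma$, a fixed set $S$ avoids $\omega'$ with probability $e^{-pT|S\setminus W|}$. Hence
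\[
 \E\big[e^{pT|S'\setminus W|-\kappa(S')};\ \omega'\text{ admissible}\big]\le1 .
\]
Since $T\eps\to\infty$, Markov's inequality and \eqref{eq:Zlow} show that, with high probability,
\[
 (1-p)|W|+E'+p|S'|\le J+\kappa(S')/T+C\eps,\qquad
 p|S'\setminus W|\le\kappa(S')/T+\eps .
\]
As $1-p\le p$, these imply $E'+|S'|\le J+2\kappa(S')/T+C\eps$. Lemma~\ref{lem:cg} now forces $\kappa(S')/T\le C\eps$. Therefore $|\{w'>0\}\setminus W|\le C\eps$ in all three cases. For $p=\frac12$, the bound $E'+|S'|\ge J-C\eps$ also gives
\begin{equation}\label{eq:half}
 E(\omega_i)+|W|\le J+C\eps,\qquad i=1,2 .
\end{equation}

We next transfer \eqref{eq:half} to $\omega$. Choose a bounded open set $V$ containing $W$ and the positivity sets of $w,w_1,w_2$, with $|V|\le|W|+C\eps$. On $H^1_0(V)$ consider the nonnegative form $\mathsf q(f)=\int|\nabla f|^2-\Lambda(V)\int f^2$. By \eqref{eq:low}, \eqref{eq:half} and (I2),
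\[
 m\Lambda(V)+|V|\le J+C\eps,\qquad \mathsf q(w_i)\le C\eps .
\]
Thus \eqref{eq:stab} holds, and the spectral gap gives $\|w_i-u_V\|_2\le C\sqrt\eps$. The function $w_1\wedge w_2$ belongs to $H^1_0(\Omega_\omega)$, has squared norm at least $m/2$, and satisfies
\[
 \mathsf q(w_1\wedge w_2)=\mathsf q(w_1)+\mathsf q(w_2)-\mathsf q(w_1\vee w_2)\le C\eps .
\]
Hence $E\le m\Lambda(V)+C\eps\le J-|W|+C\eps$. By (I2) we also have $|\{w>0\}|\ge J-E-C\eps$. These two bounds and $|\{w>0\}\setminus W|\le C\eps$ give \eqref{eq:en1}. Finally $\mathsf q(w)\le C\eps$, so $\|w-u_V\|_2\le C\sqrt\eps$. Now \eqref{eq:en2} follows from \eqref{eq:stab}, which also gives $|x_0-c_W|\le C\sqrt\eps$.
\end{proof}

\subsection{The height function and regular directions}\label{sec:height}

This subsection is deterministic. Assume \eqref{eq:en1}--\eqref{eq:en2}, and move the origin to a point within $C\sqrt\eps$ of $c_W$. Write $x=r\theta$ and $z=r-1$. Define
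\[
 h(\theta)=\inf\{r\ge\tfrac12:w(r\theta)=0\}-1,\qquad G=\{r\theta:r<1+h(\theta)\}.
\]
Put $\chi=\ind_{\{w>0\}}$ and $q=\nabla w-\chi\nabla\Ub$. We collect all error terms in the density
\[
 \sigma=|q|^2+\chi(w-\Ub)^2+|\chi-\ind_G|+|\chi-\ind_W|+\chi\ind_{\{r>r_1\}}
 +|\nabla u|^2\ind_{\{u\le\eps\}\cup\cN},
\]
and set $e(\theta)=h(\theta)^2+\int_0^\infty\sigma(r\theta)r^{d-1}\dd r$. Note that $|\nabla u|^2\le C(1+\sigma)$.

\begin{lemma}[Total defect]\label{lem:defect}
We have $\int_\Sp e\dd\theta\le C\eps$.
\end{lemma}

For $\theta_0\in\Sp$ and $\eps\le\rho\le\frac14$, put
\[
 h_0=h(\theta_0),\qquad \ell(x)=\rho+|x-\theta_0|,\qquad
 \Pi(x)=(\rho+|z|)\,\ell^{-d}+\ell^{3/2-d}.
\]
We also write $b=\rho+|\theta-\theta_0|$, so that $\ell\asymp b+|z|$ on bounded sets. The next lemma says that, in most directions, the boundary is flat down to nearly microscopic scales.

\begin{lemma}[Regular directions]\label{lem:regular}
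For every sufficiently small $\delta>0$ there is a function $\rho_\delta\ge\eps$ on $\Sp$, with $\int\rho_\delta\dd\theta\le C\eps/\delta$, that has the following property. If $\max\{\rho_\delta(\theta_0),|h_0|\}\le\rho\le\frac14$, then
\begin{enumerate}
\item[(a)] $\int\sigma\Pi\le C\delta\rho$, and in particular $\int\sigma\ell^{-d}\le C\delta$;
\item[(b)] $\int|\ind_G-\ind_{B(0,1+h_0)}|\,(\rho+|z|)\,\ell^{-d}\le C\sqrt\delta\,\rho$;
\item[(c)] $u\le C\ell$ everywhere;
\item[(d)] $\int_{\{r>1\}}w\,\ell^{-d}\le C(h_0^2/\rho+\delta\rho)$.
\end{enumerate}
The constants do not depend on $\delta$.
\end{lemma}

We call such a pair $(\theta_0,\rho)$ \emph{$\delta$-regular}. Both lemmas are proved in Appendix~\ref{app}.

\section{Change of measure by deformation}\label{sec:deform}

\subsection{The energy cost of a deformation}

Let $\psi$ be a Lipschitz vector field with compact support in $\cB$ and $\|D\psi\|_\infty\le c_0$, where $c_0$ is a small constant. Put $\Phi(x)=x+\psi(x)$ and $\cJ=\det D\Phi$. The configuration $\Phi\omega$ is obtained by moving the centers; the obstacles remain balls of radius $a\eps$. The cost of the deformation is
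\[
 \cE(\psi)=E(\Phi\omega)-E(\omega)+\int_W(\cJ-1).
\]
Let $\Theta[f]=2\nabla f\otimes\nabla f-(|\nabla f|^2-\lambda f^2)I$, and define
\begin{align*}
 \cA(\psi)&=\int\Theta[u]:D\psi+\int\big((\Lambda-\lambda)u^2-\ind_W\big)\operatorname{div}\psi,\\
 \cQ(\psi)&=\int\cJ\big(|D\Phi^{-\top}\nabla u|^2-\Lambda u^2\big)+\int_W(\cJ-1)+\cA(\psi).
\end{align*}
The terms of order zero and one in $\cQ$ cancel, so $|\cQ(\psi)|\le C\int|D\psi|^2(1+|\nabla u|^2)$. Let $\Sym D\psi$ be the symmetric part of $D\psi$, and let $\bar s(x)$ be the essential supremum of $|\Sym D\psi|$ on $B(x,6a\eps)$.

\begin{lemma}[Deformation cost]\label{lem:cost}
If $\omega$ is admissible, then $E(\Phi\omega)\le E(\omega)+C\|D\psi\|_\infty$ and
\[
 \cE(\psi)\le-\cA(\psi)+\cQ(\psi)+C\int_\cN\bar s\,|\nabla u|^2
 +C\Big(\int|D\psi|(1+|\nabla u|^2)\Big)^2 .
\]
\end{lemma}

\begin{proof}
For $x_i\in\omega$, let $s_i$ be the essential supremum of $|\Sym D\psi|$ on $B(x_i,2a\eps)$. On this ball,
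\[
 (\Phi(x)-\Phi(x_i))\cdot(x-x_i)\ge(1-s_i)|x-x_i|^2 .
\]
The preimage of the moved obstacle therefore lies in $\overline B(x_i,(1+2s_i)a\eps)$.

Put $M_i^2=\eps^{2-d}\int_{B(x_i,4a\eps)}|\nabla u|^2$. Poincar\'e's inequality and \eqref{eq:mean} give $u\le CM_i$ on $B(x_i,2a\eps)$. A radial barrier then gives $u\le CM_i(|x-x_i|-a\eps)_+/\eps$ there. For a large constant $C_1$, the function
\[
 p(x)=\max_i\ C_1s_iM_i\big(2-|x-x_i|/(a\eps)\big)_+
\]
thus dominates $u$ on the preimage of every moved obstacle. Hence $f=(u-p)_+\circ\Phi^{-1}$ belongs to $H^1_0(\Omega_{\Phi\omega})$.

On a grid cube of diameter $a\eps$ that meets $\{p>0\}$, we have $|\nabla p|+p/\eps\le Cs_iM_i/\eps$ for one $x_i$ within distance $2a\eps$ of the cube. The balls $B(x_i,4a\eps)$, one for each cube, have bounded overlap, and $\bar s\ge s_i$ on each of them. Summing over the cubes gives
\[
 \int\big(|\nabla u||\nabla p|+|\nabla p|^2+up\big)\le CP,\qquad P:=\int_\cN\bar s\,|\nabla u|^2 .
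\]
Consequently
\[
 \int\big(|\nabla f|^2-\Lambda f^2\big)\le X:=\int\cJ\big(|D\Phi^{-\top}\nabla u|^2-\Lambda u^2\big)+CP .
\]
Both $|X|$ and $|\int f^2-m|$ are at most $CP+C\int|D\psi|(1+|\nabla u|^2)$, which is at most $C\|D\psi\|_\infty$. The claims now follow from $E(\Phi\omega)-E(\omega)\le mX/\int f^2$.
\end{proof}

\subsection{Centering and the likelihood ratio}

The deformation has to be placed at the center of the sausage, which is random. We estimate this center from the obstacles. Put
\[
 \hat c(\omega)=-\frac1{v_dT}\sum_{x\in\omega,\ |x|<11}x,\qquad
 c^\circ=\E[\hat c\mid\gamma]=\frac{|W|}{v_d}\,c_W,\qquad y=\hat c+\eps\eta ,
\]
where $\eta$ is independent with density proportional to $e^{-|\eta|}$. We also adjoin an independent uniform angle $\vartheta$, to be used when $d=2$. Let
\[
 \Pp^*=\Pp(\,\cdot\mid|y|\le1).
\]
Let $\Pp^\circ$ be defined like $\Pp$, but with $y=c^\circ+\eps\eta$. Under $\Pp^\circ$, given $(\gamma,y,\vartheta)$, the configuration $\omega$ is still Poisson on $W^c$. Let $\cG$ be the event that \eqref{eq:en1}--\eqref{eq:en2} hold and $|y-c^\circ|\le\sqrt\eps$. On $\cG$ we use the notation of Section~\ref{sec:height} with the origin at $y$.

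\begin{lemma}[Centering]\label{lem:center}
We have $\Pp(|y|\le1)\ge c$ and $\Pp^*(\cG)\to1$. The densities of $\Pp$ and $\Pp^*$ with respect to $\Pp^\circ$ are bounded in $L^2(\Pp^\circ)$. The laws of $\gamma-c_W$ under $\Pp^*$ and under $\mu_t$ are at total variation distance $o(1)$.
\end{lemma}

\begin{proof}
The exponential formula for Poisson processes gives $\E[e^{2|\hat c-c^\circ|/\eps}\mid\gamma]\le Ce^{C/(T\eps^2)}\le C$. Since
\begin{equation}\label{eq:dens}
 \frac{\dd\Pp}{\dd\Pp^\circ}=e^{(|y-c^\circ|-|y-\hat c(\omega)|)/\eps}\le e^{|\hat c-c^\circ|/\eps},
\end{equation}
this density is bounded in $L^2$. It also follows that $y-c^\circ=O_P(\eps)$, so $\Pp(\cG)\to1$ and $y-c_W\to0$ in probability.

Under $\Pp$, the law of $(\gamma-c_W,c_W)$ is proportional to the product of the $\mu_t$-law of $\gamma-c_W$ and Lebesgue measure, restricted to $\{\gamma\subset\cB\}$. This restriction is void when $|c_W|\le1$ and the event in (I1) holds. Hence $c_W$ has a bounded density, $\Pp(|c_W|\le1)\ge c$, and the last assertion holds for $\Pp(\,\cdot\mid|c_W|\le1)$. The events $\{|c_W|\le1\}$ and $\{|y|\le1\}$ differ by an event of probability $o(1)$, which completes the proof.
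\end{proof}

From now on $\psi$ may depend on $(y,\vartheta)$. Define
\[
 \cL=\frac{Z(\Phi\omega)}{Z(\omega)}\,
 e^{(|y-\hat c(\omega)|-|y-\hat c(\Phi\omega)|)/\eps}\prod_{x\in\omega}\cJ(x).
\]
Since $\int(\cJ-1)=0$, the product is the density of the Poisson law of intensity $T\cJ$. The map $\Phi$ sends that law to the Poisson law of intensity $T$. Hence, for measurable $F\ge0$,
\begin{equation}\label{eq:cov}
 \E^*[F(\Phi\omega,y,\vartheta)\,\cL]\le\E^*[F(\omega,y,\vartheta)] .
\end{equation}
This is an inequality only because $Z$ can vanish. Put
\[
 N=\sum_{x\in\omega}\log\cJ(x)-T\int_{W^c}(\cJ-1),\qquad
 N'=\frac1{v_dT\eps}\sum_{x\in\omega}|\psi(x)| .
\]
Then
\begin{equation}\label{eq:logL}
 \log\cL\ge-T\cE(\psi)+N-N'+\log\frac{Y(\Phi\omega)}{Y(\omega)} .
\end{equation}

\begin{lemma}[Deformations rarely gain energy]\label{lem:gain}
Suppose that $T\|D\psi\|_2^2+\|\psi\|_1/\eps\le C$. Then
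\[
 \Pp^*\big(\cG,\ T\cE(\psi)\le-n\big)\le Ce^{-n/2}\qquad\text{for all } n .
\]
\end{lemma}

\begin{proof}
On $\cG$ we have $E\le J$, so $\Phi\omega$ is admissible by Lemma~\ref{lem:cost}. The last term of \eqref{eq:logL} is therefore bounded, and $e^{-T\cE/2}\le C\cL^{1/2}e^{(N'-N)/2}$. The exponential formula gives
\[
 \log\E^\circ e^{2(N'-N)}\le C\big(T\|D\psi\|_2^2+\|\psi\|_1/\eps\big)\le C .
\]
By Lemma~\ref{lem:center}, $\E^*e^{N'-N}\le C$. Also $\E^*\cL\le1$ by \eqref{eq:cov}. The Cauchy--Schwarz and Markov inequalities finish the proof.
\end{proof}

As a first application we fix the radius. Take $\psi=\pm\eps^{d-1}\xi(\cdot-y)$, where $\xi$ is smooth, supported in $B(0,3)$, and equal to $x$ on $B(0,2)$. By Lemma~\ref{lem:defect}, the integral of $|\nabla u|^2+u^2+\ind_W$ outside $B(y,2)$ is $O(\eps)$, and so is $\int_\cN|\nabla u|^2$. Lemma~\ref{lem:cost} gives
\[
 T\cE(\psi)\le\mp\eps^{-1}\big(2E-d|W|\big)+C .
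\]
Hence $2E-d|W|=O_P(\eps)$ by Lemma~\ref{lem:gain}. Combining this with \eqref{eq:en1}, we obtain under $\Pp^*$
\begin{equation}\label{eq:zeta}
 \zeta:=\eps+|\Lambda-\lambda|+\big||W|-v_d\big|+|y-c_W|=O_P(\eps).
\end{equation}

\subsection{A deformation that measures the height}

We now choose a field $\xi$ for which $\cA(\xi)$ is close to $-2h(\theta_0)$. The origin is at $y$. Let
\[
 P_\rho(\theta)=\frac{1-(1-\rho)^2}{dv_d\,|(1-\rho)\theta-\theta_0|^d}
\]
be the Poisson kernel. It satisfies $\int P_\rho\dd\theta=1$ and $P_\rho\le C\rho b^{-d}$.

\begin{lemma}[Test field]\label{lem:field}
For $\theta_0\in\Sp$ and $\eps\le\rho\le\frac14$ there is a deterministic Lipschitz field $\xi=\xi_{\theta_0,\rho}$, supported in $B(0,2)$, with the following properties. Write $g=\xi\cdot\theta$ and $\phi=-\xi\cdot\nabla\Ub$.
\begin{enumerate}
\item[(i)] $|\xi|\le C\ell^{3/2-d}$, $|D\xi|\le C\ell^{1-d}$, and $|\Sym D\xi|\le C\Pi$.
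\item[(ii)] $\phi\in C^{1,1}(\R^d)$, $(\Delta+\lambda)\phi=0$ in $D$, and $|(\Delta+\lambda)\phi|\le C\ell^{-d}$ outside $D$.
\item[(iii)] $\int_\Sp g=0$. For an affine function $\mathsf a$ with bounded coefficients,
$|\partial_rg(r\theta)-P_\rho(\theta)+\mathsf a(\theta)|\le C|z|b^{-d}$.
\item[(iv)] If $d=2$, let $(g_i,\phi_i)$ correspond to $(\theta_i,\rho)$ for $i=1,2$. Then $g_1(\theta_2)$ and $\int_D\nabla\phi_1\cdot\nabla\phi_2$ both equal
$-\frac1\pi\log(\rho+|\theta_1-\theta_2|)+O(\sqrt L)$. Also $\xi=g\theta$ on $\Sp$.
\end{enumerate}
\end{lemma}

The construction is in Appendix~\ref{app}. The last bound in (i) is the important one: $\Pi$ has bounded integral over $\Sp$, whereas $\ell^{1-d}$ does not.

\begin{proposition}[Linearization]\label{prop:lin}
On $\cG$, if $(\theta_0,\rho)$ is $\delta$-regular, then
\[
 |\cA(\xi)+2h_0|\le C\big(h_0^2/\rho+\sqrt\delta\,\rho+\zeta\big).
\]
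\end{proposition}

\begin{proof}
Let $\Theta[\cdot,\cdot]$ be the symmetric bilinear form associated with $\Theta$. Since $w$ and $\nabla w$ vanish almost everywhere on $\{\chi=0\}$,
\[
 \Theta[w]=\chi\,\Theta[w-\Ub]+2\Theta[w,\Ub]-\chi\,\Theta[\Ub].
\]
The first term is $O(\sigma)$. By \eqref{eq:low}, the tensor tested against $D\xi$ in $\cA(\xi)$ is therefore
\[
 2\Theta[w,\Ub]-\ind_G\,(I+\Theta[\Ub])+O(\sigma+\zeta).
\]
The error is a symmetric tensor. By Lemmas~\ref{lem:field}(i) and~\ref{lem:regular}(a), it contributes $O(\delta\rho+\zeta)$.

For smooth $f$ we have $\operatorname{div}\Theta[f,\Ub]=(\Delta f+\lambda f)\nabla\Ub$. Integrating by parts and approximating $w$ in $H^1$ gives
\[
 \int\Theta[w,\Ub]:D\xi=\int w\,(\Delta+\lambda)\phi=O(h_0^2/\rho+\delta\rho),
\]
where we used Lemmas~\ref{lem:field}(ii) and~\ref{lem:regular}(d).

The tensor $I+\Theta[\Ub]$ is divergence free and equals $2\theta\otimes\theta+O(|z|)$. Its integral against $D\xi$ over $D$ is thus $2\int_\Sp g=0$. Put $\mathcal K=r^{d-1}(I+\Theta[\Ub]):D\xi+2\mathsf a(\theta)$. Then
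\[
 \int_G(I+\Theta[\Ub]):D\xi=\int_\Sp\int_1^{1+h(\theta)}\mathcal K\dd r\dd\theta-2\int_\Sp\mathsf a h\dd\theta .
\]
Up to $O(\int h^2)$, the integrals of $h$ and $\theta h$ equal $|G|-v_d$ and $\int_Gx\dd x$. As $|G\triangle W|\le C\eps$, the last term above is $O(\zeta)$.

By Lemma~\ref{lem:field}, $|\mathcal K-2P_\rho|\le C|z|b^{-d}$ and $|\mathcal K|\le C\ell^{1-d}$. Together these give $|\mathcal K|\le C(\rho+|z|)\ell^{-d}$. By Lemma~\ref{lem:regular}(b), we may replace $h(\theta)$ by $h_0$ in the double integral at a cost $C\sqrt\delta\rho$. The resulting integral is $2h_0+O(h_0^2\int b^{-d}\dd\theta)=2h_0+O(h_0^2/\rho)$.
\end{proof}

For $\psi=s\xi$ we have $\bar s\le C|s|\Pi$, because $\rho\ge\eps$. At a $\delta$-regular pair, Lemma~\ref{lem:regular}(a) then bounds the last two terms of Lemma~\ref{lem:cost}:
\begin{equation}\label{eq:rest}
 \int_\cN\bar s\,|\nabla u|^2+\Big(\int|D\psi|(1+|\nabla u|^2)\Big)^2\le C\big(|s|\delta\rho+s^2\big).
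\end{equation}

\section{Boundary fluctuations}\label{sec:main}

We work under $\Pp^*$. We first prove a tail bound in every dimension, and then identify the limit in the plane.

\subsection{Tail bound and dimensions three and higher}

Put $\varkappa=\sqrt L$ if $d=2$, and $\varkappa=1$ if $d\ge3$.

\begin{proposition}[Tail bound]\label{prop:tail}
For every $M$ there is $n_M$ such that the following holds for $n\ge n_M$. There is a random variable $\Xi_n\ge0$ with $\E^*\Xi_n\le Ce^{-n/4}$ such that, on $\cG\cap\{\zeta\le M\eps\}$,
\[
 \int_\Sp|h|\,\ind\{|h|\ge n\varkappa\eps\}\dd\theta\le C\eps+\varkappa\eps\,\Xi_n .
\]
\end{proposition}

\begin{proof}
We will choose a large constant $K$ and then a small constant $\delta$. By Lemmas~\ref{lem:defect} and~\ref{lem:regular}, the directions with $|h|\ge1/(4K)$ or $|h|\le\rho_\delta$ contribute at most $C\eps$.

Fix $\theta_0$ and $k\ge n$. Consider the event that $\cG$ holds, $\zeta\le M\eps$, the direction $\theta_0$ is not one of those just excluded, and
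\[
 k\varkappa\eps\le h_0<2k\varkappa\eps .
\]
Put $\rho=Kk\varkappa\eps$. We may assume $\rho\le\frac14$, since otherwise the event is empty. On the event, $(\theta_0,\rho)$ is $\delta$-regular.

Take $\psi=-s\xi_{\theta_0,\rho}$ with $s=\eps^{d-1}/\varkappa$. Then $\|D\psi\|_\infty\le C/k$ and $\|\psi\|_1\le C\eps$. Moreover,
\[
 Ts^2\int_{B(0,2)}\ell^{2-2d}\le C,
\]
because the integral is $O(L)$ for $d=2$ and $O(\rho^{2-d})$ for $d\ge3$. Thus Lemma~\ref{lem:gain} applies, and Lemma~\ref{lem:regular}(a) gives $T|\cQ(\psi)|\le C$ on our event. Lemma~\ref{lem:cost}, Proposition~\ref{prop:lin} and \eqref{eq:rest} now yield
\[
 T\cE(\psi)\le-Tsh_0\Big(2-C\Big(\frac1K+K\sqrt\delta+\frac Mk\Big)\Big)+C .
\]
Choose $K$, $\delta$ and $n_M$ so that the outer bracket is at least one. Since $Tsh_0\ge k$, the event has probability at most $Ce^{-k/2}$. Negative heights are treated with $-\psi$. Multiply by $2k$, sum over $k=n,2n,4n,\dots$, and integrate over $\theta_0$.
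\end{proof}

By Lemma~\ref{lem:defect}, \eqref{eq:zeta} and Proposition~\ref{prop:tail},
\begin{equation}\label{eq:sym}
 |W\triangle B(c_W,1)|=\int_\Sp|h|\dd\theta+O_P(\eps)=O_P(\varkappa\eps).
\end{equation}

\begin{theorem}[Bounded fluctuations for $d\ge3$]\label{thm:high}
Let $d\ge3$ and $a>0$. Under $\mu_t$, the variables $R^{1-d}|W_t\triangle B(c_t,R)|$ are tight as $t\to\infty$. So are the variables $\cR_t(\theta)-R$, for every $\theta\in\Sp$.
\end{theorem}

\begin{proof}
The first claim follows from \eqref{eq:sym} and Lemma~\ref{lem:center}. By \eqref{eq:radial}, $\int|\cR^d-1|\dd\theta\le d\,|W\triangle B(c_W,1)|$. This gives the second claim for an independent uniform direction. By rotation invariance of $\mu_t$, it holds for every direction.
\end{proof}

\subsection{The Gaussian limit in the plane}

Let $d=2$, so that $T=\eps^{-2}$. We now need the likelihood ratio up to a factor $1+o(1)$. The next lemma handles the last three terms of \eqref{eq:logL}.

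\begin{lemma}[Negligible factors]\label{lem:neg}
Suppose that $\|\psi\|_\infty\le\eps^{1/8}$, $\|D\psi\|_\infty\to0$, $T\|D\psi\|_2^2\le C$ and $\|\psi\|_1+\|D\psi\|_1=o(\eps)$. Then:
\begin{enumerate}
\item[(i)] $\log\cL\ge-T\cE(\psi)+N-o_P(1)$;
\item[(ii)] $\E^*e^{2N}\le C$, and $\E^*[He^N]=\E^*[H]+o(1)$ for uniformly bounded functions $H$ of $(\gamma,y,\vartheta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\E^\circ N'\le C\|\psi\|_1/\eps\to0$, so $N'=o_P(1)$ by Lemma~\ref{lem:center}. It remains to show that $Y(\Phi\omega)/Y(\omega)\to1$ in probability.

Consider the grid squares of side $\eps^{1/8}$ that meet $\cB$ and miss $B(c_W,1)$. By \eqref{eq:en2}, at least half of each lies outside $W$. With high probability, each of them therefore contains a point of $\omega$. Poincar\'e's inequality for functions vanishing on a disc of radius $a\eps$ then shows that, for $f\in H^1_0(\Omega_{\Phi\omega})$, the integral of $f^2$ over these squares is at most $C\eps^{1/4}L\int|\nabla f|^2$.

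After translation by $c_W$, every weak $H^1$ limit of such functions thus belongs to $H^1_0(D)$. Lemma~\ref{lem:cost} gives $\Lambda(\Omega_{\Phi\omega})\le\lambda+o(1)$. By Rellich's compactness theorem, the principal eigenfunction converges to $U$ in $L^2$, and the second eigenvalue stays above $\lambda+c$. By \eqref{eq:Y}, $Y(\Phi\omega)\to m^{-1}(\int U)^2$. The same argument applies with $\psi=0$.

(ii) The exponential formula gives $\E^\circ e^{4N}\le C$, and Lemma~\ref{lem:center} gives the first claim. Under $\Pp^\circ$, weighting by $e^N$ replaces $\omega$ by a Poisson process $\omega'$ of intensity $T\cJ$ on $W^c$. Couple the two processes so that they differ by a Poisson number of points with mean at most $T\|\cJ-1\|_1=o(1/\eps)$. Each point changes $\hat c/\eps$ by at most $C\eps$. The ratio of the values of the density \eqref{eq:dens} at $\omega'$ and at $\omega$ therefore tends to one in $L^2$. Since this density is bounded in $L^2$, we get $\E[He^N]=\E[H]+o(1)$. Apply this with $H\ind\{|y|\le1\}$ in place of $H$.
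\end{proof}

\begin{theorem}[Log-correlated Gaussian fluctuations]\label{thm:clt}
Let $d=2$ and $a>0$. Let $\theta_1,\dots,\theta_k\in\Sp$ be deterministic directions, possibly depending on $t$, such that the limits
\[
 \Gamma_{ij}=\lim_{t\to\infty}\frac{-\log(R^{-1}+|\theta_i-\theta_j|)}{\log R}
\]
exist. Then, under $\mu_t$,
\[
 \Big(\frac{\cR_t(\theta_i)-R}{\sqrt{\log R}}\Big)_{i\le k}\Longrightarrow N(0,\Sigma),
 \qquad \Sigma=\frac{\Gamma}{2\pi}.
\]
In particular, $(\cR_t(\theta)-R)/\sqrt{\log t}\Rightarrow N(0,1/(8\pi))$ for every $\theta$.
\end{theorem}

\begin{proof}
We work under $\Pp^*$ and rotate all the $\theta_i$ by $\vartheta$. By Lemma~\ref{lem:center} and rotation invariance of $\mu_t$, this does not affect the limit. Put
\[
 X_i=\frac{\cR(\theta_i)-1}{\eps\sqrt L},\qquad
 \rho=\eps L^{3/4},\qquad\delta=L^{-5/8},\qquad s=\frac\eps{\sqrt L}.
\]
These choices give $\eps/\delta=o(\rho)$, $\eps\sqrt L=o(\rho)$ and $\sqrt\delta\rho=o(\eps\sqrt L)$. Fix $\tau\in\R^k$, on which constants may now depend, and take
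\[
 \psi=\frac s2\sum_i\tau_i\,\xi_{\theta_i,\rho}.
\]
By Lemma~\ref{lem:field}(i), this field satisfies the hypotheses of Lemma~\ref{lem:neg}.

\medskip\noindent\textit{Step 1: the height and the radial function.}
Each $\theta_i$ is uniform and independent of $(\gamma,\omega,y)$. By \eqref{eq:sym}, Lemma~\ref{lem:regular} and Markov's inequality, $h(\theta_i)=O_P(\eps\sqrt L)$, and each $(\theta_i,\rho)$ is $\delta$-regular with high probability. Lemma~\ref{lem:regular}(a),(b) then gives
\begin{equation}\label{eq:flat}
 \big|\big(W\triangle B(y,1+h(\theta_i))\big)\cap B(y+\theta_i,5\rho)\big|\le C\sqrt\delta\,\rho^2 .
\end{equation}
The same statements hold for the height function $h^\circ$ about $c_W$, since $\int|h^\circ|\le|W\triangle B(c_W,1)|+C\eps$. Comparing the two versions of \eqref{eq:flat} gives
\[
 |h(\theta_i)-h^\circ(\theta_i)|\le C\sqrt\delta\rho+C|y-c_W| .
\]
By \eqref{eq:radial} and Lemma~\ref{lem:defect}, $\cR(\theta_i)=1+h^\circ(\theta_i)+O_P(\eps)$. Hence $X$ is tight and
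\begin{equation}\label{eq:hX}
 h(\theta_i)=\eps\sqrt L\,(X_i+o_P(1)).
\end{equation}

\medskip\noindent\textit{Step 2: the likelihood ratio.}
Proposition~\ref{prop:lin}, \eqref{eq:zeta} and \eqref{eq:hX} give $T\cA(\psi)=-\tau\cdot X+o_P(1)$. As in \eqref{eq:rest}, the last two terms of Lemma~\ref{lem:cost} are $o_P(1/T)$.

To compute $\cQ$, write $M=D\psi$. In the plane, $\cJ D\Phi^{-\top}=(\cJ-\det M)I-M^\top$. Expanding the square gives
\[
 \cQ(\psi)=\int|M^\top\nabla u|^2+\int\det M\,\big(\ind_W-|\nabla u|^2-\Lambda u^2\big)
 +O\Big(\int|M|^3|\nabla u|^2\Big).
\]
Let $\ell_i=\rho+|x-\theta_i|$, so that $|M|\le Cs\sum_i\ell_i^{-1}$. By Lemma~\ref{lem:regular}(a)--(c),
\[
 \int\big(|\ind_W-\ind_D|+|\nabla u-\nabla U|^2\big)\ell_i^{-2}\le C,\qquad
 \big|\ind_D-|\nabla U|^2\big|+u^2\le C\ell_i .
\]
We also have $\int_{B(0,2)}\ell_i^{-2}\le CL$ and $\|M\|_\infty\to0$. The Cauchy--Schwarz inequality therefore yields
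\[
 \cQ(\psi)=\int_D|M^\top\nabla U|^2+o(s^2L).
\]
In $D$ we have $D\xi^\top\nabla U=-\nabla\phi-D^2U\,\xi$, and $\|\xi\|_2\le C$. By Lemma~\ref{lem:field}(iv), $T\cQ(\psi)=\frac12\tau\cdot\Sigma\tau+o_P(1)$. Lemmas~\ref{lem:cost} and~\ref{lem:neg} now give
\begin{equation}\label{eq:Lfinal}
 \log\cL\ge-\tau\cdot X-\tfrac12\tau\cdot\Sigma\tau+N-o_P(1).
\end{equation}

\medskip\noindent\textit{Step 3: reading the height from the obstacles.}
Let $Q_i$ be the square of side $2\rho$ centered at $y+\theta_i$, with one side parallel to $\theta_i$. Define
\[
 \widehat X_i(\omega)=\frac{2\rho^2-T^{-1}\#(\omega\cap Q_i)}{2\rho\,\eps\sqrt L}.
\]
Under $\Pp^\circ$, and hence under $\Pp^*$,
\[
 T^{-1}\#(\Phi\omega\cap Q_i)=|\Phi^{-1}(Q_i)\setminus W|+O_P(\eps\rho).
\]
By Lemma~\ref{lem:field}(i),(iv), we have $\psi=\eps\sqrt L\,((\Sigma\tau)_i\theta_i+o(1))$ uniformly on $B(y+\theta_i,5\rho)$. Thus $\Phi^{-1}(Q_i)$ is, up to an area $o(\rho\eps\sqrt L)$, the square $Q_i$ moved inward by $\eps\sqrt L(\Sigma\tau)_i$. By \eqref{eq:flat} and \eqref{eq:hX},
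\[
 |\Phi^{-1}(Q_i)\setminus W|=2\rho^2-2\rho\eps\sqrt L\,\big(X_i+(\Sigma\tau)_i+o_P(1)\big).
\]
The curvature of the circle contributes only $O(\rho^3)$ here. The same computation applies with $\psi=0$. Hence
\begin{equation}\label{eq:shift}
 \widehat X(\omega)=X+o_P(1),\qquad\widehat X(\Phi\omega)=X+\Sigma\tau+o_P(1).
\end{equation}

\medskip\noindent\textit{Step 4: identification of the limit.}
Let $F\ge0$ be bounded and Lipschitz on $\R^k$, and let $K>0$. The variable
\[
 H=F(X+\Sigma\tau)\min\{K,e^{-\tau\cdot X-\tau\cdot\Sigma\tau/2}\}
\]
is a bounded function of $(\gamma,\vartheta)$. By \eqref{eq:Lfinal} and \eqref{eq:shift},
\[
 F(\widehat X(\Phi\omega))\,\cL\ge(H-o_P(1))\,e^N,
\]
and the $o_P(1)$ term can be taken between $0$ and $H$. Lemma~\ref{lem:neg}(ii) and \eqref{eq:cov} give $\E^*H\le\E^*F(X)+o(1)$.

Let $X_\infty$ be a subsequential limit in law of $X$. Letting $K\to\infty$, we obtain
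\[
 \E\big[F(X_\infty+\Sigma\tau)\,e^{-\tau\cdot X_\infty-\tau\cdot\Sigma\tau/2}\big]\le\E F(X_\infty)
 \qquad\text{for every }\tau .
\]
By monotone convergence this extends to $F(x)=e^{\tau\cdot x}$. That choice gives $\E e^{\tau\cdot X_\infty}\ge e^{\tau\cdot\Sigma\tau/2}$. The choice $F=1$, with $-\tau$ in place of $\tau$, gives the opposite inequality. Thus $X_\infty$ has law $N(0,\Sigma)$. The last assertion of the theorem follows from $\Gamma_{11}=1$ and $\log R\sim\frac14\log t$.
\end{proof}

\subsection{Final assembly}

The Gaussian limit and the tail bound together determine the distance from the disc.

\begin{theorem}[Distance from the disc]\label{thm:area}
Let $d=2$ and $a>0$. Under $\mu_t$,
\[
 \frac{|W_t\triangle B(c_t,R)|}{R\sqrt{\log t}}\longrightarrow1\qquad\text{in probability}.
\]
\end{theorem}

\begin{proof}
Put $\tilde h=h/(\eps\sqrt L)$, and let $X$ have law $N(0,1/(2\pi))$. Take two fixed distinct directions and rotate them by $\vartheta$. By Theorem~\ref{thm:clt} and \eqref{eq:hX}, the values of $\tilde h$ in these directions converge in law to two independent copies of $X$. Computing the first two moments by dominated convergence, we get for every $n$
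\[
 \int_\Sp\min(|\tilde h|,n)\dd\theta\longrightarrow2\pi\,\E\min(|X|,n)\qquad\text{in }L^2(\Pp^*).
\]
Proposition~\ref{prop:tail} and \eqref{eq:zeta} allow us to let $n\to\infty$. Hence $\int|\tilde h|\dd\theta\to2\pi\E|X|=2$ in probability. The theorem follows from \eqref{eq:sym}, Lemma~\ref{lem:center} and $2\sqrt L\sim\sqrt{\log t}$.
\end{proof}

\section{Discussion and future directions}\label{sec:disc}

Under the conditioned law, the boundary of the Wiener sausage has bounded fluctuations for $d\ge3$ and Gaussian fluctuations of order $\sqrt{\log t}$ for $d=2$. The planar limit is determined by the second variation of the Donsker--Varadhan functional alone. The obstacle radius enters only through the error terms.

Our theorems concern given directions and volumes. They do not bound the largest displacement over all directions, which may be produced by thin excursions of the path. For $d\ge3$ we prove tightness, but neither a limit law nor a matching lower bound. The deformations use the continuity of space, so the lattice version of the question in \cite{DFSX} is not covered. There the lattice could pin the boundary in special directions.

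\appendix

\section{Technical details}\label{app}

\subsection{Proof of Lemma~\ref{lem:defect}}

Fix $\theta$. Put $f(r)=w(r\theta)$, $v=f-\Ub$, $\varrho=1+h(\theta)$ and $\dd\nu=r^{d-1}\dd r$. Define
\begin{gather*}
 \mathcal I=\int_0^\infty(f'^2+\chi-\lambda f^2)\dd\nu-\frac1d,\qquad n=\int_0^\infty(f-U)^2\dd\nu,\\
 e_0=\int_0^\varrho v'^2\dd\nu+\int_\varrho^\infty(f'^2+\chi)\dd\nu .
\end{gather*}
By \eqref{eq:low}, \eqref{eq:en1} and \eqref{eq:en2},
\begin{equation}\label{eq:raysum}
 \int n\dd\theta\le C\eps,\qquad
 \int\mathcal I\dd\theta+\int\big(|\nabla w|^2-(\partial_rw)^2\big)\le C\eps .
\end{equation}
Integration by parts gives, for $s>0$,
\begin{equation}\label{eq:ibp}
 \int_0^s(f'^2-\lambda f^2)\dd\nu=\int_0^s(v'^2-\lambda v^2)\dd\nu+s^{d-1}\Ub'(s)\big(2f(s)-\Ub(s)\big).
\end{equation}
At $s=\varrho$ the boundary term is $-h+O(h^2)$. On $(0,\varrho)$ the function $f$ can vanish only where $r<\frac12$, so $\int_0^\varrho(1-\chi)\dd\nu\le Cn$. Hence $\int_0^\varrho\chi\dd\nu-1/d=h+O(h^2+n)$. Also $\int_0^\varrho v^2\dd\nu+\int_\varrho^\infty f^2\dd\nu\le C(n+h^2)$. These facts give
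\begin{equation}\label{eq:e0}
 e_0\le\mathcal I+C(n+h^2).
\end{equation}

We claim that $e_0+h^2\le C(\mathcal I+Cn)$. Let $h_*>0$ be a small constant. If $h\le h_*$, then $|h|\le C|v(\varrho)|$. The trace inequality on $[\frac14,\varrho]$ gives, for any $\alpha>0$,
\[
 h^2\le\alpha e_0+C_\alpha(n+h_+^3).
\]
Choosing first $\alpha$ and then $h_*$ small, we obtain the claim from \eqref{eq:e0}. If $h>h_*$, then \eqref{eq:ibp} at $s=1$ gives
\[
 \mathcal I\ge\int_0^1v'^2\dd\nu-2v(1)+h_*-Cn .
\]
The trace inequality gives $2v(1)\le h_*/2+2v(1)^2/h_*\le h_*/2+\int_0^1v'^2\dd\nu+Cn$. Thus $\mathcal I+Cn\ge h_*/2\ge ch^2$, as $h$ is bounded. The claim again follows from \eqref{eq:e0}.

Writing $q_r=q\cdot\theta$, we have directly from the definitions
\[
 \int_0^\infty\big(q_r^2+\chi v^2+|\chi-\ind_G|+\chi\ind_{\{r>r_1\}}\big)\dd\nu\le C(e_0+h^2+n).
\]
The tangential parts of $q$ and $\nabla w$ agree. The claim and \eqref{eq:raysum} therefore bound by $C\eps$ the integrals of $h^2$, of $|q|^2$, and of the other terms just displayed. The remaining terms of $\sigma$ are bounded by \eqref{eq:en1}, \eqref{eq:low} and \eqref{eq:layer}, using $|\nabla w|^2\le2|q|^2+C\chi$ on $\cN$. \qed

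\subsection{Proof of Lemma~\ref{lem:regular}}

\textit{Step 1: a square function.}
Let $\Upsilon(s)=\log(1+s^2)$. For $s,s'\ge0$ we have
\[
 \Upsilon(s)\le\min(s,s^2),\qquad\Upsilon(s+s')\le2\Upsilon(s)+2\Upsilon(s'),\qquad
 \int_0^\infty\Upsilon(s/x)\dd x=\pi s .
\]
Define
\[
 \cS(\theta_0)=\int_\Sp\Upsilon\Big(\frac{|h(\theta)-h(\theta_0)|+e(\theta)}{|\theta-\theta_0|}\Big)
 \frac{\dd\theta}{|\theta-\theta_0|^{d-2}} .
\]
We show that $\int\cS\le C\int e\le C\eps$. In this step, radial integrals run over $r\ge\frac12$.

Let $I_k=(2^{-k-1},2^{-k}]$ and $e_k(\theta)=\int\sigma\ind_{\{w\in I_k\}}\dd r$, so that $\sum_ke_k\le Ce$. Pointwise, $\chi\le-C\partial_rw+C\sigma$. For $r\le r_1$ this follows from $\Ub'\le-c$, and for $r>r_1$ from $\chi+|\partial_rw|\le C\sigma$. Since $-\int\ind_{\{w\in I_k\}}\partial_rw\dd r\le2^{-k}$, the set $\{r:w(r\theta)\in I_k\}$ has length at most $C(2^{-k}+e_k)$. Therefore
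\begin{equation}\label{eq:band}
 \int|q|\ind_{\{w\in I_k\}}\dd r\le C\big((2^{-k}e_k)^{1/2}+e_k\big).
\end{equation}

Let $\beta(s)=\min\{(s-1)_+,1\}$ and $H_k(\theta)=-\int\beta(2^{k+1}w)\Ub'\dd r$. We consider only $k$ with $2^{-k}\le U(\frac12)/2$. Since $\chi\Ub'=\partial_rw-q_r$,
\[
 -\int\chi\Ub'\dd r-H_k=\int\big(1-\beta(2^{k+1}w)\big)(q_r-\partial_rw)\dd r .
\]
The first term on the left is $U(\frac12)+h+O(e)$. On the right, $-\partial_rw$ contributes exactly $\frac34\,2^{-k}$ if $w(\theta/2)\ge2^{-k}$. Otherwise its contribution is bounded, and the trace inequality on $[\frac14,\frac12]$ gives $e(\theta)\ge c$. Thus \eqref{eq:band} yields constants $a_k$ with
\[
 |h-H_k-a_k|\le C(e+A_k),\qquad A_k=\sum_{i\ge k}(2^{-i}e_i)^{1/2}.
\]
Young's convolution inequality gives $\sum_k2^kA_k^2\le Ce$. Differentiating $H_k$ and using \eqref{eq:band} again,
\[
 |\nabla_\theta H_k|\le C\big((2^ke_k)^{1/2}+2^ke_k\big).
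\]

Suppose that $|\theta-\theta_0|\in I_k$, and let $\bar e_k$ be the average of $e_k$ on the arc from $\theta$ to $\theta_0$. The value of $\Upsilon$ in the definition of $\cS$ is then at most
\[
 C\,\Upsilon\Big(\frac{e(\theta)}{|\theta-\theta_0|}\Big)+C\,\Upsilon\Big(\frac{e(\theta_0)}{|\theta-\theta_0|}\Big)
 +C2^k\big(A_k(\theta)^2+A_k(\theta_0)^2+\bar e_k\big).
\]
Integrate against $|\theta-\theta_0|^{2-d}\dd\theta\dd\theta_0$. Over all pairs, the first two terms give at most $C\int e$. On the pairs with $|\theta-\theta_0|\in I_k$, this measure is rotation invariant and has mass $O(2^{-k})$. The third term therefore gives at most $C\int(2^kA_k^2+e_k)$, and the sum over $k$ is at most $C\int e$. The remaining pairs are at distance at least $c$, and they contribute at most $C\int(h^2+e)$.

\medskip\noindent\textit{Step 2: the function $\rho_\delta$.}
Let $\varrho(\theta_0)$ be the infimum of those $\rho>0$ for which $\int e(\theta)(\rho+|\theta-\theta_0|)^{-d}\dd\theta\le\delta$. This function is $1$-Lipschitz. If $\varrho_0=\varrho(\theta_0)>0$, then
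\[
 \delta\varrho_0=\int\frac{\varrho_0\,e(\theta)}{(\varrho_0+|\theta-\theta_0|)^d}\dd\theta .
\]
Let $\alpha>0$ be a small constant. Cover $\{\varrho<\alpha\varrho_0\}$ by caps of radius $\alpha\varrho_0$ centered at a maximal $\alpha\varrho_0$-separated subset of it. Each cap has $e$-mass at most $\delta(2\alpha\varrho_0)^d$. This set thus contributes at most $C\alpha\delta\varrho_0\le\delta\varrho_0/2$. On its complement, the Lipschitz property gives
\[
 \frac{\varrho_0}{(\varrho_0+|\theta-\theta_0|)^d}\le\frac{2^d}\alpha\,\frac{\varrho(\theta)}{(\varrho(\theta)+|\theta-\theta_0|)^d},
\]
and the right side has bounded integral in $\theta_0$. Hence $\delta\int\varrho\le C\int e$. Now put
\[
 \rho_\delta(\theta_0)=\varrho(\theta_0)+\frac1\delta\Big(\eps+\cS(\theta_0)
 +\int\sigma\,\big(|z||x-\theta_0|^{-d}+|x-\theta_0|^{3/2-d}\big)\dd x\Big).
\]
The last kernel also has bounded integral in $\theta_0$, so $\int\rho_\delta\le C\eps/\delta$. For $\rho\ge\rho_\delta(\theta_0)$, property (a) is immediate, and $\cS(\theta_0)\le\delta\rho$.

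\medskip\noindent\textit{Step 3: properties (b)--(d).}
Put $\Delta h=|h(\theta)-h_0|$. Since $|h_0|\le\rho$, the ray in direction $\theta$ contributes to (b) at most
\[
 C\int_0^{\Delta h}\frac{\rho+s}{(b+s)^d}\dd s
 \le Cb^{2-d}\Big(\frac\rho b\min\Big\{1,\frac{\Delta h}b\Big\}+\Upsilon\Big(\frac{\Delta h}b\Big)\Big).
\]
By the Cauchy--Schwarz inequality, the integral over $\theta$ is at most $C\sqrt{\rho\cS(\theta_0)}+C\cS(\theta_0)$. This proves (b).

For $4\rho\le s\le C$, a fixed fraction of $B(\theta_0,s)$ lies outside $B(0,1+\rho)$. If $\delta$ is small, (a) and (b) show that $w$ vanishes on a fixed fraction of $B(\theta_0,s)$. By (a), $\int_{B(\theta_0,s)}|\nabla w|^2\le Cs^d$. Poincar\'e's inequality bounds the mean of $w$ on this ball by $Cs$. Since $u\le w+\eps$ and $\eps\le\rho$, (c) follows from \eqref{eq:mean}.

Finally put $k=h(\theta)_++e(\theta)$. The set $\{r>1:w(r\theta)>0\}$ has length at most $k$. On it, $w\le\int_1^\infty|\partial_rw|\dd r\le Ck$. Using (c), the ray contributes to (d) at most
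\[
 Cb^{2-d}\int_0^k\frac{\min\{k,b+z\}}{(b+z)^2}\dd z\le Cb^{2-d}\,\Upsilon(k/b)
 \le Ch_0^2b^{-d}+Cb^{2-d}\,\Upsilon\Big(\frac{\Delta h+e(\theta)}b\Big).
\]
Integration over $\theta$ gives (d). \qed

\subsection{Proof of Lemma~\ref{lem:field}}

\textit{Step 1: a Robin problem.}
Let $\mathcal P(x)=(1-|x|^2)/(dv_d|x-\theta_0|^d)$, and let $\mathcal P_2$ be $\mathcal P$ minus its affine Taylor polynomial at the origin. On $\overline D$ put
\[
 \phi^{(0)}(x)=\int_0^{1-\rho}\mathcal P_2(sx)\,\frac{\dd s}s .
\]
This function is harmonic and contains only spherical harmonics of degree at least two. On $\Sp$ it satisfies $\partial_r\phi^{(0)}=P_\rho-\mathsf a$, with $\mathsf a$ affine and bounded. We have $|D^n\mathcal P|\le C|x-\theta_0|^{1-d-n}$ and $|sx-\theta_0|\ge c(1-s+|x-\theta_0|)$. Therefore
\[
 |\phi^{(0)}|\le C\ell^{3/2-d},\qquad|D^n\phi^{(0)}|\le C\ell^{2-d-n}\quad(n=1,2).
\]

Consider the form $\int_D(|\nabla f|^2-\lambda f^2)+(d-1)\int_\Sp f^2$. In degree one, the radial profile $\Ub'$ solves the associated homogeneous Robin problem and has no zero in $(0,1]$. The form is thus nonnegative in degree one, and hence coercive on degrees at least two. Let $\phi^{(1)}$ be the solution, in those degrees, of
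\[
 (\Delta+\lambda)\phi^{(1)}=-\lambda\phi^{(0)}\ \text{ in }D,\qquad
 (\partial_r+d-1)\phi^{(1)}=-(d-1)\phi^{(0)}\ \text{ on }\Sp .
\]
The data are bounded in $L^1$, so $\|\phi^{(1)}\|_1\le C$ by duality.

Let $\mathsf G$ be the Green operator of $1-\Delta$ with the same Robin condition. Its kernel is at most $C|x-x'|^{2-d}$, with a logarithm instead when $d=2$. We can write $\phi^{(1)}=f_0+(1+\lambda)\mathsf G\phi^{(1)}$, where $f_0$ is the sum of the volume and boundary potentials of the data. The bound on $\phi^{(0)}$ gives $|f_0|\le C\ell^{2-d}$. The operator $\mathsf G$ preserves bounds of this form, and a fixed power of $\mathsf G$ maps $L^1$ to $L^\infty$. Iterating, we get $|\phi^{(1)}|\le C\ell^{2-d}$.

Schauder estimates \cite[Chapter 6]{GT} on $D\cap B(x,\ell(x)/4)$ now give $|D^n\phi^{(1)}|\le C\ell^{2-d-n}$ for $n=1,2$. The sum $\phi=\phi^{(0)}+\phi^{(1)}$ satisfies
\[
 (\Delta+\lambda)\phi=0\ \text{ in }D,\qquad(\partial_r+d-1)\phi=P_\rho-\mathsf a\ \text{ on }\Sp ,
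\]
and it vanishes to second order at the origin.

\medskip\noindent\textit{Step 2: the field.}
On $\overline D$ put $g=-\phi/\Ub'$. On $\Sp$ we then have $g=\phi$ and $\partial_rg=P_\rho-\mathsf a$. For $z>0$ put
\[
 g((1+z)\theta)=\beta(z)\big[3g((1-z)\theta)-2g((1-2z)\theta)\big],
\]
where $\beta$ is smooth, equals one near $0$, and vanishes for $z\ge\frac14$. The extension is $C^1$ across $\Sp$, and $|D^ng|\le C\ell^{2-d-n}$ for $n=1,2$ and $r\ge\frac12$. Define
\[
 \xi=g\,\theta-z\,\nabla_\theta g ,
\]
where $\nabla_\theta$ is the spherical gradient at fixed $r$. On $B(0,\frac12)$ this field is uniformly Lipschitz, since $\phi$ vanishes to second order at the origin. Properties (ii) and (iii), and the first two bounds in (i), follow.

In the decomposition $\R\theta\oplus\theta^\perp$, the radial, mixed and tangential blocks of $\Sym D\xi$ are
\[
 \partial_rg,\qquad-\tfrac12z\,\nabla_\theta\partial_rg,\qquad r^{-1}\big(gI-z\nabla_\theta^2g\big).
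\]
The last two are $O(\Pi)$ by the bounds on $g$. For the first, use (iii) when $|z|\le b$, and $|Dg|\le C\ell^{1-d}$ otherwise. This proves (i).

If $d=2$, then in polar coordinates
\[
 \phi^{(0)}=\frac1\pi\sum_{k\ge2}\frac{((1-\rho)r)^k}k\cos k(\theta-\theta_0).
\]
The data for $\phi^{(1)}$ are bounded in $L^2$, so $\phi^{(1)}$ is bounded in $H^1\cap L^\infty$. Summing the series shows that $\phi^{(0)}_1(\theta_2)$ and $\int_D\nabla\phi^{(0)}_1\cdot\nabla\phi^{(0)}_2$ both equal $-\frac1\pi\log(\rho+|\theta_1-\theta_2|)+O(1)$. The terms involving $\phi^{(1)}$ are $O(\sqrt L)$. This proves (iv). \qed

\end{document}
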